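\documentclass[11pt,leqno]{report}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \underline{Step #1}.}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Weakly nonlinear surface waves\\ and the creasing of elastic solids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
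We study the plane compression of an incompressible elastic half-space with a free surface. Biot's linear theory predicts that the surface of a neo-Hookean solid stays flat down to the stretch $\lambda_B\simeq 0.54$ and then wrinkles. Experiments and simulations show sharp creases instead, at a stretch close to $0.65$. We prove that energy minimizers do become singular strictly before Biot's instability. There is a stretch $\lambda_c$, with $\lambda_B<\lambda_c<1$, above which the flat state is the only periodic minimizer. Below $\lambda_c$, minimizers exist and none of them is a $C^1$ embedding. In particular, a smooth wrinkled state never minimizes the energy.

\bigskip
The inequality $\lambda_c>\lambda_B$ comes from a static version of the duality method that Pierre and Coulombel use for surface waves in magnetohydrodynamics. It extends to isotropic materials with a nondegenerate Biot threshold. The same duality formula shows that, above $\lambda_B$, the energy cannot decrease without a finite distortion of the surface itself. Smooth minimizers are ruled out by a maximum principle for the pressure, which allows us to lower the energy of a wrinkle by inserting into it a small copy of itself.
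\end{abstract}

\tableofcontents

\chapter*{Notations}

\noindent{\bf The domains.} $\T:=\R/2\pi\mathbb{Z}$, the cylinder $\cC:=\T\times\R$, the body $\Omega:=\T\times(-\infty,0)$, and its surface $\Gamma:=\T\times\{0\}$.

\medskip\noindent{\bf The parameters.} The stretch $\lambda\in(0,1)$, $\eta:=\lambda^2$, and $F_\lambda:=\diag(\lambda,\lambda^{-1})$.

\medskip\noindent{\bf Miscellanea.} $\nabla^\perp\psi:=(\p_2\psi,-\p_1\psi)$. The cofactor matrix of $M$ is $\cof M$, and $M:M'$ is the Euclidean product of matrices. The norm of $L^2(\Omega)$ is $\|\cdot\|$. Integrals are taken over $\Omega$ unless another domain is shown.

\chapter{Introduction and main result}

\section{Motivation}

We consider an incompressible neo-Hookean solid, with stored energy $W(F)=|F|^2/2$, that occupies the half-plane $\{x_2<0\}$ and has a traction free surface. The deformation $y$ and the pressure $P$ satisfy:
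\begin{equation}\label{system}
\begin{cases}
\dv(\nabla y-P\cof\nabla y)=0\,,\quad \det\nabla y=1\,, & x_2<0\,,\\
(\nabla y-P\cof\nabla y)\,e_2=0\,, & x_2=0\,.
\end{cases}
\end{equation}
The \emph{flat state} $y=F_\lambda x$, $P=\lambda^{-2}$ solves \eqref{system} for every $\lambda$. Biot \cite{Biot} found that it becomes linearly unstable at the stretch $\lambda_B\simeq0.5437$, whose square is the real root of
\begin{equation}\label{lopatinskii}
\mathcal{D}(\eta):=\eta^3+\eta^2+3\,\eta-1\,.
\end{equation}
At this stretch the Rayleigh waves of all wavelengths have speed zero, and one expects the surface to wrinkle.

Such wrinkles are not what is observed. Gent and Cho \cite{GC} reported sharp creases at $\lambda\simeq0.65$. Finite element computations by Hohlfeld and Mahadevan \cite{HM1,HM2} and by Hong, Zhao and Suo \cite{HZS} recovered this value, and found that a crease has finite strain however small it is. We refer to \cite{CT,PAEHT} for later asymptotic and numerical studies. The picture that emerges has two parts: the flat state stops minimizing the energy \emph{strictly before} Biot's threshold, and it is replaced by a \emph{singular} state, with no smooth wrinkled minimizer in between. To our knowledge, neither part has been proved.

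The rigorous theory provides necessary conditions. Ball and Marsden \cite{BM} showed that smooth minimizers are quasiconvex at the boundary. This implies the linear condition of Agmon, which is here Biot's criterion, see \cite{SS,MS}. These works do not decide whether the two conditions break down at different stretches for \eqref{system}. The work closest to ours on this point is the formal expansion of Cao and Hutchinson \cite{CH}. They identified the cubic interaction between Biot's modes as the reason why wrinkles are unstable and very sensitive to imperfections.

Our starting point is the analysis by Pierre and Coulombel \cite{PC} of weakly nonlinear surface waves on current vortex sheets, which continues \cite{Hunter,AH}. There, a duality formula computes the obstruction to the existence of a corrector without solving for that corrector, and the obstruction is absorbed by the slow evolution of the leading amplitude. In a static problem nothing can absorb it, and it appears in the energy as a cubic term. We use the duality formula twice: to evaluate this term, and to control correctors that are neither small nor smooth.

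The second part of the picture concerns states of large amplitude, and needs more than an expansion. We combine a maximum principle for the pressure, which goes back to Bauman, Owen and Phillips \cite{BOP}, with the blow-up argument of \cite{BM}. The two are joined by a device that localizes a periodic deformation while keeping it exactly incompressible and one-to-one.

\section{The functional framework}

We use the flat state as reference configuration. We thus write $y=\phi(z)$ with $z=F_\lambda x$ and $\phi(z)=z+w(z)$, where $w$ is periodic in $z_1$. The problem has no length scale, so we fix the period to be $2\pi$ and regard $\phi$ as a map from $\Omega$ to $\cC$. Incompressibility reads:
\begin{equation}\label{constraint}
\dv w+\det\nabla w=0\,.
\end{equation}

\begin{definition}[Admissible and regular displacements]
The class $\cA$ consists of the maps $w\in H^1_{\rm loc}(\overline\Omega;\R^2)$ with $\nabla w\in L^2(\Omega)$ that satisfy \eqref{constraint} almost everywhere, together with
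\begin{equation}\label{injective}
\int_\Omega f\circ\phi\;\le\;\int_\cC f\qquad\text{for all continuous } f\ge0\,.
\end{equation}
An element of $\cA$ is \emph{flat} if it is constant. It is \emph{regular} if $\nabla w$ is uniformly continuous and $\phi$ is one-to-one on $\overline\Omega$.
\end{definition}

Condition \eqref{injective} is a form of the non-interpenetration condition of Ciarlet and Ne\v{c}as \cite{CN}. It allows self-contact. The energy per period, relative to the flat state, is:
\begin{equation}\label{defI}
I_\lambda(w):=\int_{-\infty}^0\!\int_\T\big(W(\nabla\phi\,F_\lambda)-W(F_\lambda)\big)\,{\rm d}z_1\,{\rm d}z_2\,.
\end{equation}
The horizontal mean of $\p_1w_1$ is zero. By \eqref{constraint}, that of $\p_2w_2$ is the mean of $-\det\nabla w$. Hence $I_\lambda=E_\lambda/(2\lambda^2)$, where:
\begin{equation}\label{defE}
E_\lambda(w):=\int\lambda^4\,|\p_1w|^2+|\p_2w|^2-2\det\nabla w\,.
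\end{equation}
A \emph{minimizer} at the stretch $\lambda$ is a point where $E_\lambda$ attains its infimum over $\cA$.

\section{The main result}

\begin{theorem}\label{thm_main}
For the neo-Hookean material, there exists a stretch $\lambda_c$ with
\[
\lambda_B<\lambda_c<1
\]
such that the following properties hold:
\begin{itemize}
\item for $\lambda_c<\lambda<1$, the minimizers are exactly the flat states,
\item for $\lambda=\lambda_c$, the flat states are minimizers, and they are the only regular ones,
\item for $0<\lambda<\lambda_c$, minimizers exist, they have negative energy, and none of them is regular.
\end{itemize}
\end{theorem}

Below $\lambda_c$, every minimizer therefore loses $C^1$ regularity or touches itself. This already happens on the interval $(\lambda_B,\lambda_c)$, where the flat state is linearly stable. The next result shows that on this interval the surface must be distorted by a finite amount. In particular, the surface strain of the minimizers does not tend to zero as $\lambda\uparrow\lambda_c$.

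\begin{theorem}\label{thm_meta}
Let $\lambda_B<\lambda<1$. There exists $\delta>0$, locally uniform with respect to $\lambda$, such that $E_\lambda(w)\ge\delta\,\|\nabla w\|^2$ for every $w\in\cA$ whose trace on $\Gamma$ is $\delta$-Lipschitz.
\end{theorem}

No smallness is required inside the body, in contrast with uniqueness results for small strains such as \cite{SpSp}. Note that this metastability comes with no energy barrier. Indeed, $w_n:=n^{-1}w(n\,\cdot)$ satisfies $E_\lambda(w_n)=E_\lambda(w)/n$ and $\|\nabla w_n\|^2=\|\nabla w\|^2/n$.

The gap between the two thresholds is not special to neo-Hookean solids. Let $W(F)=\mathsf{w}(|F|^2)$ with $\mathsf{w}$ smooth, which is the general form of an isotropic incompressible material in plane strain. Let $\cV$ be the space of fields $\xi=\nabla^\perp\psi$, where $\psi\in C^\infty(\cC)$ vanishes for large $z_2$ and decays exponentially, with all its derivatives, as $z_2\to-\infty$. The flow $\Phi^\xi_\eps$ of such a field consists of area preserving diffeomorphisms of $\cC$. The second variation $Q_\lambda(\xi)$ is the coefficient of $\eps^2$ in $I_\lambda(\Phi_\eps^\xi-{\rm id})$.

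\begin{theorem}\label{thm_general}
Assume that, at some stretch $\lambda_0$, a mode $\xi=\nabla^\perp(f(z_2)\sin z_1)\in\cV$ satisfies:
\begin{equation}\tag{H}\label{hyp}
Q_{\lambda_0}(\xi)=0\,,\qquad \p_\lambda Q_\lambda(\xi)|_{\lambda=\lambda_0}\neq0\,,\qquad f'(0)\neq0\,.
\end{equation}
Then there is a smooth regular displacement $w$ such that $I_\lambda(w)<0$ for all $\lambda$ close to $\lambda_0$.
\end{theorem}

Assumption \eqref{hyp} says that $\xi$ is a neutral mode, that it changes stability transversally, and that it stretches the surface.

Some questions are left open. We do not compute $\lambda_c$, and we do not decide whether a nonflat minimizer exists at $\lambda=\lambda_c$. Nor do we describe the singularities: Theorem \ref{thm_main} does not assert that they lie on $\Gamma$, or that they have the folded shape seen in simulations.

The article is organized as follows. Chapter \ref{ch_min} defines $\lambda_c$ and constructs minimizers. Chapter \ref{ch_lin} contains the normal mode analysis and the duality formula. In Chapter \ref{ch_wnl} we prove that $\lambda_c>\lambda_B$, as well as Theorems \ref{thm_meta} and \ref{thm_general}. Chapter \ref{ch_reg} rules out regular nonflat minimizers and completes the proof of Theorem \ref{thm_main}. Appendix \ref{app_alg} computes an interaction coefficient, and Appendix \ref{app_reg} proves an interior estimate.

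\chapter{The minimization problem}\label{ch_min}

We set $A(w):=\|\p_1w\|^2$, so that $E_\lambda=E_0+\lambda^4A$, and define $\lambda_c$ by:
\begin{equation}\label{deflc}
\lambda_c^4:=\sup\Big\{-\frac{E_0(w)}{A(w)}\ \Big/\ w\in\cA\,,\ A(w)>0\Big\}\,.
\end{equation}
Proposition \ref{prop_gap} below shows that the supremum is positive. If $A(w)=0$, then $E_\lambda(w)=\|\p_2w\|^2$. It follows that $E_\lambda>0$ on nonflat displacements for $\lambda>\lambda_c$, that $E_{\lambda_c}\ge0$, and that $E_\lambda$ takes negative values for $\lambda<\lambda_c$.

\begin{proposition}\label{prop_exist}
There holds $\lambda_c<1$, and minimizers exist for every $\lambda\in(0,1)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop_exist}]
\step{1} The upper bound. If the singular values of $\nabla\phi$ are $\nu$ and $1/\nu$, then:
\[
\dist^2(\nabla\phi,SO(2))\le(\nu-1/\nu)^2=|\nabla\phi|^2-2\det\nabla\phi=|\nabla w|^2-2\det\nabla w\,.
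\]
We cut $\Omega$ into squares $S$ of side $2\pi$. By the rigidity theorem \cite[Theorem 3.1]{FJM}, each square has a rotation $R$ such that $\int_S|\nabla\phi-R|^2\le C\int_S\dist^2(\nabla\phi,SO(2))$. The mean of $\p_1\phi$ over $S$ is $e_1$, so $|R-I|^2$ obeys the same bound. Summing over the squares gives $E_1(w)\ge c\,\|\nabla w\|^2$, whence $\lambda_c^4\le1-c$.

\step{2} Existence. We use the identity $\det\nabla w=\p_1(w_1\p_2w_2)-\p_2(w_1\p_1w_2)$ and Wirtinger's inequality $|\int_\T w_1\p_1w_2|\le\frac12\int_\T|\p_1w|^2$. The latter allows us to integrate by parts down to $z_2=-\infty$. With $d:=2\lambda^{-4}$ and $\theta:=\min(1,|z_2|/d)$, we split $\det\nabla w=\theta\det\nabla w-(1-\theta)\dv w$ and get:
\[
E_\lambda(w)=\lambda^4\|\p_1w\|^2+\|\p_2w\|^2+2\int(1-\theta)\dv w+\frac2d\int_{\{-d<z_2<0\}}w_1\,\p_1w_2\,.
\]
The third term is at most $C\|\nabla w\|$ in absolute value, and the fourth at most $\lambda^4A(w)/2$. After adding constants, a minimizing sequence thus has a subsequence that converges weakly in $H^1_{\rm loc}(\overline\Omega)$ and almost everywhere. The last two terms pass to the limit by Rellich's theorem, and the first two are lower semicontinuous. The limit satisfies \eqref{constraint} by weak continuity of the Jacobian, and \eqref{injective} by Fatou's lemma.
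\end{proof}

\chapter{Analysis of the linearized problem}\label{ch_lin}

The bilinear form associated with $E_\lambda$ is:
\[
\cQ(v,r):=\int\eta^2\,\p_1v\cdot\p_1r+\p_2v\cdot\p_2r-\cof\nabla v:\nabla r\,.
\]

\section{The normal modes}

Let $k\ge1$ be an integer, let $\vartheta$ be either $kz_1$ or $kz_1+\pi/2$, and let $f(s)=\alpha\,{\rm e}^s+\beta\,{\rm e}^{\eta s}$. The pair
\begin{equation}\label{modes}
v:=\frac1k\,\big(f'(kz_2)\sin\vartheta\,,\,-f(kz_2)\cos\vartheta\big)\,,\qquad q:=-(1-\eta^2)\,\alpha\,{\rm e}^{kz_2}\cos\vartheta\,,
\end{equation}
solves the linearized interior equations $\dv v=0$ and $(\eta^2\p_1^2+\p_2^2)\,v=\nabla q$. Since $\eta\neq1$, the numbers $f_0:=f(0)$ and $f_1:=f'(0)$ can be chosen freely. The traces of the modes \eqref{modes} therefore form a Fourier basis for the maps from $\Gamma$ to $\R^2$ with zero mean.

\section{The duality formula}

\begin{lemma}[Duality]\label{lem_dual}
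Let $(v,q)$ be given by \eqref{modes}. For every $r$ with $\nabla r\in L^2(\Omega)$, there holds:
\begin{equation}\label{duality}
\cQ(v,r)=\int q\,\dv r+\int_\Gamma{\bf t}\cdot r\,,
\end{equation}
where
\[
{\bf t}:=\Big(\big((1+\eta)f_1+(1-\eta)f_0\big)\sin\vartheta\,,\,-\big((1-\eta)f_1+\eta(1+\eta)f_0\big)\cos\vartheta\Big)\,.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_dual}]
The matrix $\cof\nabla v$ is divergence free. An integration by parts thus gives \eqref{duality} with ${\bf t}=(\p_2v_1+\p_1v_2\,,\,\p_2v_2-\p_1v_1-q)|_\Gamma$. We conclude by using $f''(0)=(1+\eta)f_1-\eta f_0$ and $(1-\eta)\,\alpha=f_1-\eta f_0$.
\end{proof}

By \eqref{duality}, modes with different phases $\vartheta$ are orthogonal for $\cQ$, and:
\begin{equation}\label{impedance}
\cQ(v,v)=\frac\pi k\,\Big((1+\eta)\,f_1^2+2\,(1-\eta)\,f_0f_1+\eta\,(1+\eta)\,f_0^2\Big)\,.
\end{equation}
The determinant of the form in parentheses is the increasing function $\mathcal{D}(\eta)$ of \eqref{lopatinskii}. This form is therefore positive definite exactly when $\lambda>\lambda_B$, which is Biot's criterion. Since $\mathcal{D}(1/3)>0$, we have $\lambda_B^2<1/3$.

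Consider now the profile:
\begin{equation}\label{defg}
g(s):=(1+\eta^2)\,{\rm e}^s-2\,{\rm e}^{\eta s}\,.
\end{equation}
For $f=g$ we find ${\bf t}=(0\,,\,(1-\eta)\,\mathcal{D}(\eta)\cos\vartheta)$, which vanishes at $\lambda=\lambda_B$. At that stretch, the modes \eqref{modes} with $f=g$ and $\vartheta=kz_1$ are Biot's surface waves. We denote them by $(\xi^k,q^k)$.

\chapter{The weakly nonlinear analysis}\label{ch_wnl}

\section{The first corrector at Biot's threshold}

\begin{proposition}\label{prop_gap}
There exists $w\in\cA$ with $E_{\lambda_B}(w)<0$. Consequently $\lambda_c>\lambda_B$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop_gap}]
Let $\lambda=\lambda_B$, $\xi:=\xi^1+\xi^2$ and $q:=q^1+q^2$. We cut off the stream function of $\xi$ in $\{z_2\ge1\}$, so that $\xi\in\cV$. The displacement $w_\eps:=\Phi_\eps^\xi-{\rm id}$ belongs to $\cA$ and has an expansion
\[
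w_\eps=\eps\,\xi+\eps^2\,w^{(2)}+O(\eps^3)\,,
\]
which holds for the gradients in $L^2(\Omega)$. At order $\eps^2$, the constraint \eqref{constraint} gives $\dv w^{(2)}=-\det\nabla\xi$. This is all we need to know about the corrector. Indeed, Lemma \ref{lem_dual} with ${\bf t}=0$ yields $\cQ(\xi,\xi)=0$ and $\cQ(\xi,w^{(2)})=\int q\dv w^{(2)}$. Hence:
\[
E_{\lambda_B}(w_\eps)=-2\,\eps^3\int q\,\det\nabla\xi+O(\eps^4)\,.
\]
The coefficient of $\eps^3$ is computed in Appendix \ref{app_alg}, and it is positive. We conclude by choosing $\eps<0$ small.
\end{proof}

\section{General materials}

For a general material we do not compute the interaction of the first two harmonics. We let one long wave interact with two short waves instead. This limit of the interaction kernel is the one that enters Hunter's stability condition \cite{Hunter}. It reduces to the effect on short waves of a change in the background stretch.

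\begin{proof}[Proof of Theorem \ref{thm_general}]
We write $F:=F_{\lambda_0}$, $Q:=Q_{\lambda_0}$ and $\sigma(G):=2\,\mathsf{w}'(|G|^2)\,GG^T$. The matrix $\sigma(F)$ is diagonal, so the first variation $\int\sigma(F):\nabla\zeta$ vanishes for all $\zeta\in\cV$. By continuity in $\lambda$, it is enough to find $w$ with $I_{\lambda_0}(w)<0$. This is immediate if $Q$ takes a negative value, so we assume $Q\ge0$ on $\cV$. The zero set of $Q$ is then a linear space, and by scaling it contains all the fields $k^{-1}\xi(k\,\cdot)$.

\step{1} Reduction to one cubic coefficient. For a large integer $N$, we set:
\[
\zeta:=N^{-1}\xi(N\,\cdot)+(N+1)^{-1}\xi((N+1)\,\cdot)\,,\qquad \mathcal{F}(\eps,\delta):=I_{\lambda_0}\big(\Phi^\xi_\eps\circ\Phi^\zeta_\delta-{\rm id}\big)\,.
\]
To second order, the composed map differs from the time one flow of $\eps\xi+\delta\zeta$ by a commutator, which belongs to $\cV$. The Taylor polynomial of degree two of $\mathcal{F}$ is therefore $Q(\eps\xi+\delta\zeta)=0$. If the coefficient $c_N$ of $\eps\,\delta^2$ is not zero, then $\mathcal{F}$ takes negative values near the origin, and the proof is complete.

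\step{2} The limit $N\to\infty$. The number $c_N$ is the coefficient of $\delta^2$ in:
\[
\p_\eps\mathcal{F}(0,\delta)=\int\sigma(\nabla\Phi_\delta^\zeta\,F):(\nabla\xi)\circ\Phi_\delta^\zeta\,.
\]
Let $\mathbb{B}[\zeta]$ be the coefficient of $\delta^2$ in $\sigma(\nabla\Phi_\delta^\zeta F)$. It is a linear combination, with constant coefficients, of products $\nabla\zeta\,\nabla\zeta$ and $\zeta\,\nabla^2\zeta$. The terms produced by expanding $(\nabla\xi)\circ\Phi_\delta^\zeta$ are $O(N^{-1}{\rm e}^{cNz_2})$ for some $c>0$. Hence $c_N=\int\mathbb{B}[\zeta]:\nabla\xi+O(N^{-2})$.

We introduce the fast variables $(\theta,Z):=Nz$. To leading order, $N\zeta$ and its fast derivatives are those of
\[
\xi(\theta,Z)+\xi(\theta+z_1,Z)=2\cos(z_1/2)\,\xi(\theta+z_1/2,Z)\,.
\]
Averaging over $\theta$ and integrating in $Z$, we obtain:
\[
\lim_{N\to\infty}N\,c_N=\int_\T(2+2\cos z_1)\ \Big(\frac1{2\pi}\int\mathbb{B}[\xi]\Big):\nabla\xi(z_1,0)\,{\rm d}z_1\,.
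\]
With $S:=\diag(1,-1)$, the matrix $\nabla\xi(z_1,0)$ is the sum of $f'(0)\cos z_1\,S$ and of a constant matrix times $\sin z_1$. The limit thus equals $f'(0)\int\mathbb{B}[\xi]:S$.

\step{3} Identification of the limit. The number $\int\mathbb{B}[\xi]:S$ is the derivative at $t=0$ of the coefficient of $\delta^2$ in
\[
\int W({\rm e}^{tS}\,\nabla\Phi^\xi_\delta\,F)-W({\rm e}^{tS}F)\,.
\]
Let $L_t:=\diag(1,{\rm e}^{-2t})$ and $\xi_t:=L_t\,\xi\circ L_t^{-1}\in\cV$. Then ${\rm e}^{tS}\nabla\Phi^\xi_\delta(z)\,F=\nabla\Phi_\delta^{\xi_t}(L_tz)\,F_{\lambda_0{\rm e}^t}$, so this coefficient is ${\rm e}^{2t}\,Q_{\lambda_0{\rm e}^t}(\xi_t)$. The function $t\mapsto Q(\xi_t)$ is nonnegative and vanishes at $t=0$, hence so does its derivative. We end up with:
\[
\lim_{N\to\infty}N\,c_N=\lambda_0\,f'(0)\,\p_\lambda Q_\lambda(\xi)|_{\lambda=\lambda_0}\,,
\]
which is not zero by \eqref{hyp}.
\end{proof}

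\section{Metastability above Biot's threshold}

We go back to the neo-Hookean material. An arbitrary displacement will be written as a linear wave plus a corrector that vanishes on $\Gamma$.

\begin{proof}[Proof of Theorem \ref{thm_meta}]
All constants below are locally uniform for $\lambda\in(\lambda_B,1)$. Let $v$ be the sum of a constant and of modes \eqref{modes} that has the same trace as $w$. Let $q$ be the associated pressure, let $r:=w-v$, and let $m$ be the $\dot H^{1/2}(\Gamma)$ seminorm of the trace. By \eqref{impedance}, we have $\cQ(v,v)\ge c\,m^2$. Since $r$ vanishes on $\Gamma$, we have $\int\det\nabla r=0$ and $\cQ(r,r)\ge\eta^2\|\nabla r\|^2$. Lemma \ref{lem_dual}, summed over the modes, and \eqref{constraint} give $\cQ(v,r)=\int q\dv w=-\int q\det\nabla w$. Therefore:
\begin{equation}\label{split}
E_\lambda(w)\ge c\,m^2+\eta^2\,\|\nabla r\|^2-2\int q\,\det\nabla w\,.
\end{equation}

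\step{1} Bounds for the linear wave. By \eqref{modes}, each entry of $\nabla v$ is a linear combination of functions $h(z)$ and $h(z_1,\eta z_2)$, and $q$ is a linear combination of functions $h(z)$. Here $h$ is the harmonic extension of $\p_1w_1|_\Gamma$ or $\p_1w_2|_\Gamma$, or the conjugate of such an extension. These functions satisfy $\|h\|\le C\,m$. They also satisfy $|\nabla h|\le C\delta/|z_2|$, because the extensions are bounded by $\delta$ and conjugation preserves $|\nabla h|$. It follows that:
\[
\int h^4=\frac12\int z_2^2\,\Delta(h^4)=6\int z_2^2\,h^2\,|\nabla h|^2\le C\,\delta^2\,m^2\,.
\]
To justify the first equality, apply it to $h(\cdot-te_2)$ and let $t\downarrow0$. We get $\|q\|+\|\nabla v\|\le Cm$ and $\|\det\nabla v\|\le C\delta m$. In particular $|\int q\det\nabla v|\le C\delta m^2$.

\step{2} The terms that involve the corrector. With $u:=v+r/2$, there holds $\det\nabla w-\det\nabla v=\cof\nabla u:\nabla r$. This function is in $L^2(\Omega)$ by \eqref{constraint} and Step 1. For $q_t:=q(\cdot-te_2)$, an integration by parts and Hardy's inequality give:
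\[
\Big|\int q_t\,\cof\nabla u:\nabla r\Big|=\Big|\int r\cdot(\cof\nabla u\,\nabla q_t)\Big|\le C\delta\,\|r/z_2\|\,\|\nabla u\|\le C\delta\,\big(m^2+\|\nabla r\|^2\big)\,.
\]
We let $t\downarrow0$. For $\delta$ small, the last term in \eqref{split} is absorbed by the first two. Since $\|\nabla w\|\le Cm+\|\nabla r\|$, the result follows after decreasing $\delta$.
\end{proof}

\chapter{Regular minimizers are flat}\label{ch_reg}

Let $w$ be regular. Then $\nabla w$ is bounded and tends to zero as $z_2\to-\infty$, so $\phi$ is proper. It is therefore a $C^1$ diffeomorphism from $\overline\Omega$ onto the closure of the domain $D\subset\cC$ that lies below the simple closed curve $\phi(\Gamma)$. On $\overline D$ we define:
\[
B:=\big((\nabla\phi\,F_\lambda)\,(\nabla\phi\,F_\lambda)^T\big)\circ\phi^{-1}\,.
\]
We say that $w$ is an \emph{equilibrium} if:
\begin{equation}\label{equilibrium}
\int_DB:\nabla\xi=0\qquad\text{for all divergence free }\xi\in C_c^\infty(\cC;\R^2)\,.
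\end{equation}
This is a weak form of \eqref{system}. Regular minimizers are equilibria, as is seen by composing $\phi$ on the left with the flow of $\xi$.

The results of this chapter are the following two propositions. The first holds for equilibria of any amplitude, whether stable or not.

\begin{proposition}[Overcompression]\label{prop_over}
Let $w$ be a regular equilibrium at the stretch $\lambda$ that is not flat. Then there exist $z^0\in\Gamma$, $R\in SO(2)$ and $0<\mu<\lambda$ such that:
\begin{equation}\label{local}
\nabla\phi(z^0)\,F_\lambda=R\,F_\mu\,.
\end{equation}
\end{proposition}

\begin{proposition}[Insertion]\label{prop_insert}
Let $w$ be regular and satisfy \eqref{local} at some point of $\Gamma$. If $E_\mu(w^\star)<0$ for some regular $w^\star$, then $w$ is not a minimizer at the stretch $\lambda$.
\end{proposition}

\section{The maximum principle for the pressure}

\begin{proof}[Proof of Proposition \ref{prop_over}]
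By \eqref{equilibrium} and de Rham's theorem, there is a distribution $P$ such that:
\begin{equation}\label{pressure}
\dv({\bf 1}_D\,B)=\nabla P\quad\text{in }\cC\,.
\end{equation}
We normalize $P$ to vanish on the connected set $\cC\setminus\overline D$. We shall use Ne\v{c}as' inequality \cite[Chapter IV]{BF}: if $\nabla p=\dv M$ in a disc $U$ and $M\in L^2(U)$, then $p\in L^2(U)$, and $p$ differs from its mean by at most $C\|M\|_{L^2(U)}$ in $L^2(U)$.

Let $X=(u,v):=F_\lambda^{-1}\phi^{-1}$, which is locally well defined in $D$. Then:
\[
\det\nabla X=1\,,\qquad B=\cof(\nabla X^T\nabla X)=\nabla^\perp u\otimes\nabla^\perp u+\nabla^\perp v\otimes\nabla^\perp v\,.
\]
Lemma \ref{lem_interior} in Appendix \ref{app_reg} shows that $X\in W^{2,4}_{\rm loc}(D)$. It also shows that $P$ is continuous in $D$, and that its oscillation on a disc is controlled by that of $\nabla X$ on the double disc, as soon as the latter is small.

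\step{1} The pressure on the surface. Let $y_n\in D$ tend to $\phi(z^0)$ with $z^0\in\Gamma$, and let $r_n:=\dist(y_n,\p D)$. We rescale the disc of center $y_n$ and radius $3r_n$ to a fixed disc. Then ${\bf 1}_DB$ converges in $L^2$ to ${\bf 1}_HB_0$. Here $H$ is a half-plane, whose normal $\nu$ is the normal to $\p D$ at $\phi(z^0)$, and $B_0=GG^T$ with $G:=\nabla\phi(z^0)F_\lambda$.

The rescaled pressures vanish on a fixed open set. By Ne\v{c}as' inequality, they converge in $L^2$ to a function $P_0$ that vanishes outside $H$ and solves $\nabla P_0=\dv({\bf 1}_HB_0)$. Hence $P_0=p_0{\bf 1}_H$ with $B_0\nu=p_0\nu$. The oscillation bound gives $P(y_n)\to p_0$.

Since $\nu$ is parallel to $G^{-T}e_2$, we have $G^TGe_2=p_0e_2$. In other words, $G=RF_\mu$ for some rotation $R$ and some $\mu>0$, and $p_0=\mu^{-2}$. Thus $P$ extends continuously to $\overline D$, and \eqref{local} holds at every point of $\Gamma$ with $P=\mu^{-2}$. It remains to prove that $P>\lambda^{-2}$ somewhere on $\p D$.

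\step{2} The pressure at infinity. By the second component of \eqref{pressure}, the horizontal mean of ${\bf 1}_DB_{22}-P$ is constant. It vanishes above $D$, hence everywhere. As $y_2\to-\infty$, we have $B_{22}\to\lambda^{-2}$, and the oscillation of $P$ on horizontal circles tends to zero. Therefore $P\to\lambda^{-2}$ uniformly.

\step{3} The differential inequality. This computation is, in substance, that of \cite{BOP}. Taking the divergence of \eqref{pressure} in $D$ gives:
\[
\Delta P=-2\det\nabla^2u-2\det\nabla^2v\,,
\]
so $P\in W^{2,2}_{\rm loc}(D)$. At a given point, we rotate the coordinates and the pair $(u,v)$ so that $\nabla X=\diag(a,b)$ with $ab=1$. Denoting derivatives by subscripts, \eqref{pressure} and the derivatives of $\det\nabla X=1$ read, almost everywhere:
\[
P_1=b\,v_{12}-a\,u_{22}\,,\quad P_2=a\,u_{12}-b\,v_{11}\,,\quad b\,u_{11}+a\,v_{12}=0\,,\quad b\,u_{12}+a\,v_{22}=0\,.
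\]
We eliminate $u_{11},u_{22},v_{11},v_{22}$ and obtain:
\begin{equation}\label{bop}
\Delta P=4\,(u_{12}^2+v_{12}^2)-2\,a\,v_{12}\,P_1-2\,b\,u_{12}\,P_2\;\ge\;-K\,|\nabla P|^2\,,
\end{equation}
where $K:=\frac14\sup|\nabla X|^2$. Hence ${\rm e}^{KP}$ is subharmonic in $D$.

\step{4} Conclusion. Assume that $P\le\lambda^{-2}$ on $\p D$. By Step 2 and the maximum principle, the superharmonic function $V:={\rm e}^{K/\lambda^2}-{\rm e}^{KP}$ is nonnegative. Far below the surface, its horizontal mean is a concave nonnegative function of $y_2$ that tends to zero at $-\infty$. Such a function is zero. The strong maximum principle now gives $V\equiv0$, so $P$ is constant. Then \eqref{bop} yields $u_{12}=v_{12}=0$, and the four relations of Step 3 yield $\nabla^2X=0$. Thus $\nabla w$ is constant, hence zero. This contradicts the assumption that $w$ is not flat.
\end{proof}

\section{Localizing a periodic deformation}

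We need generating functions. Let $\phi={\rm id}+w$ be a $C^1$ area preserving map with $\nabla w$ small. We assume that it is defined on a half-plane $\{z_2\le c\}$, or near a boundary point of such a half-plane. Then $p:=(\phi_1(z),z_2)$ is a system of coordinates, and the form $w_2\,{\rm d}p_1-w_1\,{\rm d}p_2$ is closed by \eqref{constraint}. It is therefore the differential of a $C^2$ function $s(p)$, and:
\begin{equation}\label{generating}
z=(p_1+\p_2s\,,\,p_2)\,,\qquad\phi(z)=(p_1\,,\,p_2+\p_1s)\,.
\end{equation}
Conversely, any $s$ with a small Hessian defines an area preserving map through \eqref{generating}, since both Jacobians with respect to $p$ equal $1+\p_1\p_2s$.

\begin{lemma}[Localization]\label{lem_loc}
Let $w^\star$ be regular with $E_\mu(w^\star)<0$. There exists a one-to-one, area preserving, $C^1$ map $\widehat\phi$ from $\{z_2\le0\}\subset\R^2$ to $\R^2$, equal to the identity outside a compact set, such that:
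\[
\widehat I:=\int_{\{z_2<0\}}W(\nabla\widehat\phi\,F_\mu)-W(F_\mu)\;<\;0\,.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_loc}]
We lift $\phi^\star={\rm id}+w^\star$ to the half-plane, where it is still one-to-one.

\step{1} Truncation in depth. Let $d$ be large. The supremum $\omega$ of $|\nabla w^\star|$ on $\{z_2\le1-d\}$ tends to zero as $d\to\infty$. In this region $\phi^\star$ has a generating function $s$, with $\nabla s$ periodic and $|\nabla^2s|\le C\omega$. We add a constant to $w^\star$ so that $\nabla s$ has zero mean on the line $\{p_2=-d\}$. Then $s$ is periodic. After normalizing it, we have $|s|+|\nabla s|\le C\omega$ for $|p_2+d|\le1$.

We multiply $s$ by a fixed cut-off function of $p_2+d$, equal to $1$ for $p_2\ge-d$ and to $0$ for $p_2\le-d-1$. This defines an area preserving map $\widetilde\phi={\rm id}+\widetilde w$. It equals $\phi^\star$ for $z_2\ge-d$, and the identity for $z_2\le-h$, where $h:=d+1$.

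On $\{z_2\le-d\}$ we have $|\nabla\widetilde w|\le C\omega$. So $\widetilde\phi$ maps this set bijectively onto the region below the graph $\phi^\star(\{z_2=-d\})$, just as $\phi^\star$ does. Hence $\widetilde\phi$ is one-to-one. Finally, $E_\mu(\widetilde w)\to E_\mu(w^\star)$ as $d\to\infty$. We fix $d$ such that $E_\mu(\widetilde w)<0$.

\step{2} Lateral truncation. Near the surface, $\widetilde\phi$ is far from the identity, and a cut-off would destroy the constraints. We let the surface slide down into the undeformed region instead. For an integer $n$, let $t\ge0$ be smooth, equal to $0$ on $[-2\pi n,2\pi n]$ and to $h$ outside $[-2\pi n-1,2\pi n+1]$, with $t'$ bounded independently of $n$. The shear $\Sigma(z):=(z_1,z_2-t(z_1))$ is an area preserving diffeomorphism of $\R^2$ that maps $\{z_2\le0\}$ into itself. We set:
\[
\widehat\phi:=\Sigma^{-1}\circ\widetilde\phi\circ\Sigma\,.
\]
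This map is one-to-one and area preserving, and its gradient is bounded independently of $n$. It is the identity outside $[-2\pi n-1,2\pi n+1]\times[-h,0]$. It equals $\widetilde\phi$ for $|z_1|\le2\pi n-\sup|\widetilde w|$. Therefore $\widehat I=n\,\mu^{-2}E_\mu(\widetilde w)+O(1)$, which is negative for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_insert}]
We follow \cite{BM}, with compositions in place of sums. Let $L:=F_\lambda F_\mu^{-1}$. For $z$ near $0$ with $z_2\le0$, we set:
\[
\gamma(z):=R^T\big(\phi(z^0+Lz)-\phi(z^0)\big)\,.
\]
The map $\gamma$ is area preserving, and $\nabla\gamma(0)=I$ by \eqref{local}. In the new variable the energy density is $W(\nabla\gamma\,F_\mu)$. We extend the generating function of $\gamma$ across $\{p_2=0\}$ as a $C^2$ function. This extends $\gamma$ to an area preserving $C^1$ diffeomorphism $\overline\gamma$ of a neighborhood of $0$.

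Let $\widehat\phi$ be given by Lemma \ref{lem_loc}. For small $r>0$, we replace $\gamma$ by $\overline\gamma(r\,\widehat\phi(\cdot/r))$. This changes $\phi$ only within a distance $O(r)$ of $z^0$. The new map is area preserving, and it is one-to-one on a fixed neighborhood of $z^0$ in $\overline\Omega$. The image of the rest of the body stays at a positive distance from $\phi(z^0)$, because $\phi$ is one-to-one and proper. So the new map is one-to-one for small $r$, and it defines an element of $\cA$. By continuity of $\nabla\overline\gamma$, the energy $I_\lambda$ changes by $r^2(\widehat I+o(1))$, which is negative.
\end{proof}

\section{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We define $\lambda_c$ by \eqref{deflc}. Propositions \ref{prop_exist} and \ref{prop_gap} give $\lambda_B<\lambda_c<1$ and the existence of minimizers. The sign of the minimum, and the uniqueness for $\lambda>\lambda_c$, were obtained after \eqref{deflc}. It remains to show that a regular minimizer $w$, at any stretch $\lambda$, is flat.

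Assume that it is not. Since $E_\lambda(w)\le0$, we have $A(w)>0$. Proposition \ref{prop_over} provides a point of $\Gamma$ where \eqref{local} holds with $\mu<\lambda$. Then:
\[
E_\mu(w)=E_\lambda(w)-(\lambda^4-\mu^4)\,A(w)<0\,.
\]
Proposition \ref{prop_insert}, applied with $w^\star:=w$, shows that $w$ is not a minimizer. This contradiction completes the proof.
\end{proof}

\appendix

\chapter{The interaction coefficient}\label{app_alg}

We keep the notation of the proof of Proposition \ref{prop_gap} and set $\alpha:=1+\eta^2$. We write $g_k,g_k',g_k''$ for the values at $kz_2$ of the function \eqref{defg} and of its derivatives. Then $\xi=\nabla^\perp\psi$ and $\det\nabla\xi=\psi_{11}\psi_{22}-\psi_{12}^2$, with sums over $k=1,2$:
\[
\psi_{11}=-\sum g_k\sin kz_1\,,\qquad\psi_{22}=\sum g_k''\sin kz_1\,,\qquad\psi_{12}=\sum g_k'\cos kz_1\,.
\]
The pressure is $q=-(1-\eta^4)\sum{\rm e}^{kz_2}\cos kz_1$. The coefficients of $\cos z_1$ and $\cos2z_1$ in $\det\nabla\xi$ are respectively:
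\[
-\tfrac12\,\big(g_1g_2''+2\,g_1'g_2'+g_1''g_2\big)\qquad\text{and}\qquad\tfrac12\,\big(g_1g_1''-(g_1')^2\big)\,.
\]
Hence $-2\int q\det\nabla\xi=\pi\,(1-\eta^4)\,(J_2-J_1)$, where:
\begin{align*}
J_1&:=\int_{-\infty}^0{\rm e}^{z_2}\big(g_1g_2''+2g_1'g_2'+g_1''g_2\big)\,{\rm d}z_2=\alpha^2-\alpha\,(1+\eta)-\frac{2\,\alpha\,(1+\eta)^2}{3+\eta}+\frac{16\,\eta^2}{1+3\eta}\,,\\
J_2&:=\int_{-\infty}^0{\rm e}^{2z_2}\big(g_1g_1''-(g_1')^2\big)\,{\rm d}z_2=-\frac{2\,\alpha\,(1-\eta)^2}{3+\eta}\,.
\end{align*}
Collecting the terms, we get:
\[
J_2-J_1=\alpha\,\eta\,(1-\eta)+\frac{8\,\eta\,(1-3\eta)\,(1-\eta^2)}{(3+\eta)\,(1+3\eta)}\,,
\]
which is positive because $\eta=\lambda_B^2<1/3$.

\chapter{An interior estimate}\label{app_reg}

We denote by $U_r$ the disc of center $0$ and radius $r$.

\begin{lemma}\label{lem_interior}
Given $M>0$, there exist $\omega_0,C>0$ with the following property. Let $X\in C^1(U_r;\R^2)$ and $P\in L^2(U_r)$ satisfy:
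\[
\det\nabla X=1\,,\qquad\dv\cof(\nabla X^T\nabla X)=\nabla P\,.
\]
Assume that $|\nabla X-G|\le\omega\le\omega_0$ in $U_r$, where $\det G=1$ and $|G|\le M$. Then $X\in W^{2,4}(U_{r/2})$, and $P$ is continuous on $U_{r/2}$ with oscillation at most $C\omega$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_interior}]
By scaling we take $r=1$. Since $\cof(\nabla X^T\nabla X)=|\nabla X|^2I-\nabla X^T\nabla X$, we have $\curl\dv(\nabla X^T\nabla X)=0$. Let $\chi\in C_c^\infty(U_1)$ equal $1$ on $U_{3/4}$, and set:
\[
H:=\nabla\big(\chi\,(X-X(0)-Gy)\big)\,,\qquad Z:=\Delta^{-1}\curl\dv\,.
\]
Then $|H|\le C\omega$. The functions
\[
h_1:=Z(G^TH+H^TG+H^TH)\,,\qquad h_2:=\cof G:H+\det H
\]
are $O(\omega)$ in $L^2(\R^2)$. In $U_{3/4}$, the first is harmonic and the second vanishes.

The Fourier transform of $H$ has the form $p\otimes\xi$. The linear parts of $h_1$ and $h_2$ act on it as $\pm\,p\cdot G\xi^\perp$ and $p\cdot(\cof G)\xi$. The vectors $G\xi^\perp$ and $(\cof G)\xi$ are orthogonal and nonzero for $\xi\neq0$, so these two relations can be inverted. We obtain:
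\[
H=T\,\mathcal{N}(H)+h\,.
\]
Here $\mathcal{N}$ is a quadratic map, and $T$ is a Fourier multiplier whose symbol is homogeneous of degree zero and smooth away from the origin. The function $h$ is the image of $(h_1,h_2)$ under a multiplier of the same kind, so it is $O(\omega)$ in $C^1(U_{2/3})$.

Let $\theta\in C_c^\infty(U_{2/3})$ equal $1$ on $U_{1/2}$. Then:
\[
\theta H=T\big(\theta\,\mathcal{N}(H)\big)+[\theta,T]\,\mathcal{N}(H)+\theta\,h\,.
\]
The commutator $[\theta,T]$ gains one derivative in $L^4$, so the gradients of the last two terms are $O(\omega)$ in $L^4$. If $\mathsf{D}$ denotes a difference quotient, then $|\mathsf{D}(\theta\mathcal{N}(H))|\le C\omega\,|\mathsf{D}(\theta H)|+C\omega^2\,|\mathsf{D}\theta|$. Since $T$ is bounded on $L^4$, we get:
\[
\|\mathsf{D}(\theta H)\|_{L^4}\le C\omega\,\|\mathsf{D}(\theta H)\|_{L^4}+C\omega\,.
\]
For $\omega_0$ small, this gives $\|\nabla^2X\|_{L^4(U_{1/2})}\le C\omega$. The same bound follows for $\nabla P$, and we conclude by Morrey's inequality.
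\end{proof}

\end{document}
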